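\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\rP}{\mathsf P}
\newcommand{\gE}{\mathfrak E}
\newcommand{\gF}{\mathfrak F}
\newcommand{\cM}{\mathcal M}
\newcommand{\hM}{\widehat M}
\newcommand{\hg}{\widehat g}
\newcommand{\hL}{\widehat L}
\newcommand{\Ro}{\mathring R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
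\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Negative Einstein metrics on connected sums of $S^2\times S^2$]
{Negative Einstein metrics on connected sums of $S^2\times S^2$ via a two-scale cross-cutoff ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an Einstein metric of negative scalar curvature on the connected sum of $4N^3+48N-1$ copies of $S^2\times S^2$, with its standard smooth structure, for every sufficiently large even integer $N$. Hence a closed simply connected Einstein four-manifold of negative scalar curvature need not be K\"ahler, and the same smooth manifold may carry a metric of positive Ricci curvature. The new metrics are linearly unstable. We start from hyperbolic manifolds tiled by ideal 24-cells. After Dehn filling, their fundamental groups are normally generated by closed geodesics of length of order $1/N$. We replace these geodesics by small copies of the Riemannian Schwarzschild metric. This self-similar singular perturbation is treated with the cross-cutoff ansatz of Costabel, Dalla Riva, Dauge and Musolino, which turns the linearized equation into a $2\times2$ system that can be inverted by a Neumann series.
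\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim}
Let $(Z,g)$ be a closed four-manifold with $\Ric_g=-3g$. By the theorem of Aubin and Yau \cite{Au,Ya}, every complex surface with ample canonical bundle carries such a metric, and many of these surfaces are simply connected. Two long-standing questions ask how typical these examples are; see \cite{Be,An10} for background.
\begin{enumerate}
\item If $Z$ is simply connected, must $g$ be K\"ahler?
\item Does the existence of $g$ prevent the smooth manifold $Z$ from carrying a metric of positive scalar curvature?
\end{enumerate}
We show that both answers are negative. Our main result, Theorem \ref{T:main}, provides a metric with $\Ric_g=-3g$ on
\[
  \#_k\,(S^2\times S^2),\qquad k=4N^3+48N-1,
\]
for all sufficiently large even $N$.

\subsection{State of the art}
Apart from locally symmetric and K\"ahler metrics, closed negative Einstein manifolds have come from two gluing constructions. Anderson \cite{An06} and Bamler \cite{Ba} fill the cusps of a hyperbolic manifold along long curves. Fine and Premoselli \cite{FP} treat branched covers of hyperbolic four-manifolds, and Hamenst\"adt and J\"ackel \cite{HJ} do so in all dimensions $n\ge4$. Both constructions give aspherical manifolds. We know of no earlier simply connected example that is not K\"ahler.

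There is no topological obstacle to obtaining simply connected manifolds by Dehn filling. Ivan\v si\'c \cite{Iv} found a link of tori in $S^4$ with hyperbolic complement, and Saratchandran \cite{Sa} found such links in connected sums of $S^2\times S^2$. But the meridians of such a link cannot all be long, so that the theorem of Anderson and Bamler does not apply.

As for the second question, LeBrun \cite{Le} proved that a negative K\"ahler--Einstein metric on a closed four-manifold realizes the Yamabe invariant, which excludes positive scalar curvature. Catanese and LeBrun \cite{CL} found Einstein metrics of opposite signs on one manifold in dimensions $8,12,\dots$. In dimension four their two manifolds are homeomorphic but not diffeomorphic. A related problem is whether closed Einstein manifolds of nonpositive scalar curvature are always linearly stable, as they are under the curvature or holonomy assumptions of \cite{Ko,DWW}. Our examples are not.

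The analytic method comes from a different subject. Costabel, Dalla Riva, Dauge and Musolino \cite{CDDM} study the Dirichlet problem on a domain in which a conical point is replaced by a small copy of a fixed pattern. Their ansatz, which goes back to \cite{MNP}, cuts off the slow unknown at the small scale and the fast unknown at the large scale. By treating the two unknowns as independent, they obtain an operator matrix whose diagonal consists of the two limit problems and which is inverted by a Neumann series. We apply this idea to the linearized Einstein equation. Their expansion in generalized power series is not needed here.

Several other ingredients are borrowed. The local model for our surgery is the small black hole of Hawking and Page \cite{HP}, which has the same conformal infinity as the quotient of hyperbolic space by a short translation. Our cusp fillings have the topology of quotients of the periodic black holes of Myers \cite{My} and Korotkin--Nicolai \cite{KN}. Manifolds tiled by 24-cells are studied in \cite{RT,KM}. The use of $L^2$ coercivity to obtain pointwise bounds on manifolds of large volume follows \cite{FP,HJ}.

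\subsection{Storyline of the paper}
We label the facets of the ideal 24-cell by means of the Hopf map. This produces hyperbolic manifolds $M$ in which every cusp section is a rectangular torus with sides in the proportion $1:N:N$. We call $\lambda$ the short side and $\sigma$ a suitably chosen long side. The labeling has the property that
\begin{equation}\label{E:generate}
  \text{the curves $\lambda$ and $\sigma$ of all the cusps normally generate $\pi_1(M)$.}
\end{equation}

The long curves $\sigma$ are killed by Dehn filling. This gives a closed manifold $\hM$ with an approximately Einstein metric. In $\hM$ the curves $\lambda$ become closed geodesics of length $4\pi\eps$, where $\eps=1/(3N)$, with embedded tubular neighborhoods of fixed radius. At scale $\eps$ such a neighborhood looks like the flat space $S^1\times\R^3$. This is also the geometry at infinity of the Ricci-flat Schwarzschild metric on $\rP=\R^2\times S^2$, in which the circle bounds a disc. Inserting copies of $\rP$ kills the curves $\lambda$ and gives a simply connected manifold $Z$.

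To solve the linearized Einstein equation $Lh=F$ on $Z$, we write
\[
  h=\Phi\,u+\varphi\,U .
\]
Here $u$ lives on $\hM$ and $U$ on the copies of $\rP$. The function $\Phi$ cuts off at distance $\eps$ from the geodesics, and $\varphi$ at a fixed distance. We obtain a system
\[
 \begin{pmatrix}\hL&T_{M,\rP}\\ T_{\rP,M}&L_\rP\end{pmatrix}
 \begin{pmatrix}u\\U\end{pmatrix}
 =\begin{pmatrix}F_M\\F_\rP\end{pmatrix}.
\]
The operator $\hL$ is coercive. The Schwarzschild metric has zero modes that correspond to moving the geodesic, but a finite symmetry group removes them, and $L_\rP$ is then invertible. The transfer operator $T_{M,\rP}$ is bounded and $T_{\rP,M}$ is $O(\eps^{1/4})$. So the system has a uniformly bounded inverse (Theorem \ref{T:inverse}), and a contraction argument yields the Einstein metric (Theorem \ref{T:Einstein}).

It remains to identify $Z$. We show that it is spin and that it arises from the four-torus by surgeries on circles. Wall's stabilization theorem then gives the diffeomorphism type (Theorem \ref{T:diffeo}).

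\subsection{Extensions}
Products with simply connected K\"ahler--Einstein manifolds give simply connected, non-K\"ahler, negative Einstein manifolds in all even dimensions $n\ge8$. We do not treat odd dimensions, nor values of $k$ other than those above, and we give no explicit lower bound for the admissible $N$.

\subsection{Plan of the paper}
Section \ref{S:prelim} introduces the manifolds, the norms and the equation. Section \ref{S:limit} treats the two limit problems, and Section \ref{S:cross} couples them. The nonlinear equation is solved in Section \ref{S:nonlin}. Section \ref{S:top} identifies the manifold and concludes. Appendix \ref{S:kernel} contains the vanishing theorem on the Schwarzschild space.

\section{Preliminaries}\label{S:prelim}

\begin{notation}
Throughout, $N$ is a large even integer and $\eps=1/(3N)$. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $N$. We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. On symmetric two-tensors we use the Lichnerowicz and Bianchi operators
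\[
 \Delta_Lh=\nabla^*\nabla h-2\Ro h+\Ric\circ h+h\circ\Ric,
 \qquad \beta h=\delta h+\tfrac12d\tr h,
\]
with the conventions of \cite{Be}. On functions, $\Delta=\dv\nabla$.
\end{notation}

\subsection{The hyperbolic manifolds}
Identify $\R^4$ with the quaternions. Let $\mathcal T$ be the group of the 24 units $\pm1,\pm\qi,\pm\qj,\pm\qk,\frac12(\pm1\pm\qi\pm\qj\pm\qk)$. In the Klein model of $\mathbb H^4$, the regular ideal 24-cell is
\[
 \Pi=\{x:\ |x|<1,\ \langle x,v\rangle\le1/\sqrt2\ \text{ for all }v\in\mathcal T\}.
\]
Its facets are ideal octahedra, indexed by $v\in\mathcal T$. The facets $v$ and $v'$ meet in $\mathbb H^4$ exactly when $\langle v,v'\rangle=\frac12$, and then at a right angle. The ideal vertices are the 24 points $p_v=(1+\qi)v/\sqrt2$, and their horospherical sections are cubes. We give the facet $v$ and the vertex $p_v$ the \emph{label}
\[
 \alpha(v)=\bar v\,\qi\,v\in\{\pm\qi,\pm\qj,\pm\qk\}.
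\]

\begin{lemma}\label{L:labels}
(i) The facets with label $\alpha(v)$ are $v,\qi v,-v,-\qi v$.

(ii) The labels of the facets adjacent to $v$ are exactly the four labels orthogonal to $\alpha(v)$.

(iii) In the cube at $p_v$, the facets $v$ and $\qi v$ are opposite. The other two pairs of opposite facets have labels $(\alpha',-\alpha')$ and $(\alpha'',-\alpha'')$, where $\alpha(v),\alpha',\alpha''$ are mutually orthogonal.
\end{lemma}

\begin{proof}
Statement (i) holds because the centralizer of $\qi$ in $\mathcal T$ is generated by $\qi$. Right multiplication by $\mathcal T$ preserves $\Pi$ and acts on the labels by rotations, so we may take $v=1$. The eight adjacent facets and their labels are
\begin{equation}\label{E:neighbors}
 v_u^\pm=\tfrac12(1\pm\qi)(1+u),\qquad \alpha(v_u^\pm)=\qi u,
 \qquad u\in\{\pm\qj,\pm\qk\}.
\end{equation}
The facets at $p_1$ are $1$, $\qi$ and the four $v_u^+$. The opposite pairs are the orthogonal ones, namely $\{1,\qi\}$ and $\{v_u^+,v_{-u}^+\}$.
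\end{proof}

Write $(\mathbf e_0,\mathbf e_1,\mathbf e_2)=(\qi,\qj,\qk)$, with indices $c\in\Z/3$. On $T^3=(\R/2N\Z)^3$, let $s_{\mathbf e_c}$ be the reflection $x_c\mapsto-x_c$ and $s_{-\mathbf e_c}$ the reflection $x_c\mapsto2-x_c$. These six reflections generate a product $G$ of three dihedral groups of order $2N$, with fundamental domain $[0,1]^3$.

Let $W$ be the right-angled Coxeter group generated by the reflections $s_v$ in the facets of $\Pi$. By Lemma \ref{L:labels} (ii), $s_v\mapsto s_{\alpha(v)}$ defines a surjective homomorphism $W\to G$. Let $\Gamma$ be its kernel. Mutually adjacent facets are sent to different factors of $G$, so point stabilizers inject and $\Gamma$ acts freely. It consists of words of even length. Thus
\[
 M=\Gamma\backslash\mathbb H^4
\]
is an oriented hyperbolic manifold, tiled by $8N^3$ copies of $\Pi$, on which $G$ acts.

Consider a vertex with label $\alpha=\pm\mathbf e_c$. By Lemma \ref{L:labels} (iii), the image of its stabilizer in $G$ is the product of $\langle s_\alpha\rangle$ and the two dihedral factors of index $c+1$ and $c+2$. Hence $N$ cusps lie over this vertex, and $M$ has $24N$ cusps in all. Each of the $N$ cusps has section $(\R/2\Z)\times(\R/2N\Z)^2$, with coordinates $(\xi,x_{c+1},x_{c+2})$. The factors $c+1$ and $c+2$ act on it in the standard way. The factor $c$ permutes the $N$ cusps and preserves $x_{c+1}$ and $x_{c+2}$. Put
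\[
 (\theta,\phi,z)=\tfrac{2\pi}{3N}\,(\xi,x_{c+1},x_{c+2}).
\]
Then $\theta$ has period $4\pi\eps$, while $\phi$ and $z$ have period $4\pi/3$. We denote the $\theta$-circle by $\lambda$ and the $\phi$-circle by $\sigma$. For $R=c_0N$, with a small fixed $c_0>0$, the cusps have disjoint neighborhoods with the metric
\[
 r^{-2}dr^2+r^2(d\phi^2+dz^2+d\theta^2),\qquad 0<r<4R .
\]

\subsection{Geometric setting}
In each cusp we replace the hyperbolic metric, as in \cite{An06}, by
\begin{equation}\label{E:filling}
 \hg=\frac{dr^2}{V}+V\,d\phi^2+r^2(dz^2+d\theta^2),
 \qquad V=r^2-\frac{\chi(r/R)}{r},\qquad r\ge1 .
\end{equation}
As $V(1)=0$ and $V'(1)=3$, the $\phi$-circle closes up smoothly at $r=1$. We obtain a closed Riemannian manifold $(\hM,\hg)$, the Dehn filling of $M$ along the curves $\sigma$. Its volume is $O(N^3)$. The tensor $\Ric_{\hg}+3\hg$ is supported in the regions $R\le r\le2R$, where it is $O(N^{-3})$ together with its derivatives.

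Each filled cusp contains the two closed geodesics $\{r=1,\ z=z_\gamma\}$, $z_\gamma\in\{0,2\pi/3\}$. Let $\gamma$ run over these $48N$ geodesics. If $\varrho$ is the distance to $\{r=1\}$ and
\[
 y=\big(\varrho\cos\tfrac{3\phi}2,\ \varrho\sin\tfrac{3\phi}2,\ z-z_\gamma\big),
 \qquad \rho=|y|,
\]
then near $\gamma$ we have
\begin{equation}\label{E:e}
 \hg=g_{\rm flat}+e,\qquad g_{\rm flat}=d\theta^2+dy^2,\qquad e=O(\rho^2).
\end{equation}
The coefficients of $e$ are smooth functions of $y$ that do not depend on $N$. The \emph{tubes} are the sets $\{\rho\le8\rho_0\}$. The small constant $\rho_0$ will be fixed in Proposition \ref{P:inner}; in particular the tubes are disjoint and lie in $\{r<3/2\}$. Outside the tubes we set $\rho=8\rho_0$.

The \emph{pattern} is $\rP=\R^2\times S^2$ with the complete Ricci-flat metric
\begin{equation}\label{E:Schw}
 g_\eps=f\,d\theta^2+f^{-1}d\rho^2+\rho^2g_{S^2},
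 \qquad f=1-\eps/\rho,\quad \rho\ge\eps,\quad\theta\in\R/4\pi\eps\Z .
\end{equation}
It is isometric to $\eps^2g_1$. On $\{\rho>\eps\}$ we regard $(\rho,\omega)\in(\eps,\infty)\times S^2$ as polar coordinates of $y\in\R^3$.

\begin{definition}
The manifold $Z$ is obtained from $\hM$ by replacing, for each $\gamma$, the set $\{\rho\le2\eps\}\cong S^1\times D^3$ with the subset $\{\rho\le2\eps\}\cong D^2\times S^2$ of $\rP$. The gluing is given by the coordinates $(\theta,y)$.
\end{definition}

Let $G_0$ be generated by the maps $x_c\mapsto-x_c$ and $x_c\mapsto x_c+N$, $c\in\Z/3$. It is a subgroup of $G$ because $N$ is even. It permutes the tubes by maps of the form $(\theta,y)\mapsto(\pm\theta+{\rm const},Oy)$ with $O\in O(3)$. So it acts on $Z$ and on the disjoint union of $48N$ copies of $\rP$. In a cusp over a vertex with label $\pm\mathbf e_c$, the element $(x_{c+1},x_{c+2})\mapsto(x_{c+1}+N,-x_{c+2})$ preserves both tubes and acts on each of them by
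\begin{equation}\label{E:even}
 (\theta,y)\mapsto(\theta,-y).
\end{equation}
We call a tensor on $\rP$ \emph{even} if it is invariant under \eqref{E:even}.

The two model metrics have curvature tensors of the same algebraic form. In the natural orthonormal frames the curvature operator is diagonal, and the tangent space splits into two orthogonal planes. Both planes have sectional curvature $\kappa+w$, and the four mixed planes have curvature $\kappa-w/2$. Here $(\kappa,w)=(-1,r^{-3})$ for \eqref{E:filling} on $\{r\le R\}$, and $(\kappa,w)=(0,\rho^{-3})$ for $g_1$. Let $J$ be the difference of the metrics of the two planes. Write a trace-free tensor as $h=h_0+h_1+h_2$, where $h_0$ is a multiple of $J$, $h_1$ is the mixed part, and $h_2$ is trace-free on each plane. Then
\begin{equation}\label{E:Rring}
 \Ro h=-\kappa h+2w\,h_0+\tfrac w2\,h_1-w\,h_2,\qquad \Ro g=3\kappa g.
\end{equation}

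\subsection{Functional setting}
We use the two cutoff functions
\begin{equation}\label{E:cutoffs}
 \Phi=1-\chi\big(\rho/(2\eps)\big),\qquad \varphi=\chi\big(\rho/(2\rho_0)\big).
\end{equation}
The approximate solution is the $G_0$-invariant metric $g'$ on $Z$ given by
\begin{equation}\label{E:gprime}
 g'=\begin{cases}
 g_\eps+\Phi e&\text{on }\{\rho\le\rho_0\},\\
 \hg+\chi(\rho/\rho_0)(g_\eps-g_{\rm flat})&\text{on }\{\rho\ge4\eps\}.
 \end{cases}
\end{equation}
The two expressions agree on the overlap, by \eqref{E:e}. Moreover $g'=\hg$ where $\rho\ge2\rho_0$.

For a tensor $h$ on $(Z,g')$ or $(\rP,g_\eps)$ we set
\[
 |h|_m(x)=\sum_{j\le m}\rho(x)^j\sup|\nabla^jh|+\rho(x)^{m+1/2}\,[\nabla^mh]_{1/2}.
\]
The suprema and the H\"older seminorm are those of $\exp_x^*h$ on the ball of radius $c\rho(x)$, with $c$ small and fixed. At this scale the pulled-back metrics have uniformly bounded geometry, so Schauder estimates hold with uniform constants. On $\hM$ we use the same definition with $\rho$ replaced by the constant $8\rho_0$. From \eqref{E:e}, \eqref{E:Schw} and \eqref{E:gprime} we get, for each $m$,
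\begin{equation}\label{E:close}
 |g'-g_\eps|_m\lesssim\rho^2+\eps/\rho_0\ \text{ in the tubes},
 \qquad |g'-\hg|_m\lesssim\eps/\rho\ \text{ on }\{\rho\ge2\eps\}.
\end{equation}
The constant in the first estimate does not depend on $\rho_0$.

We cover $\hM$ by a family $\mathcal B$ consisting of the $24N$ \emph{cores} $\{r<2\}$ and of balls of radius $1/10$. The centers of the balls form a maximal $1/20$-separated subset of the complement of the cores. The balls do not meet the tubes, so $\mathcal B$ also gives a cover of $Z$. Let $\vol B$ be the $\hg$-volume of $B\in\mathcal B$, and $B^+$ its $1$-neighborhood. Only the $\theta$-circles collapse, and they have length $4\pi\eps r$. Therefore
\begin{equation}\label{E:volB}
 N\vol B\gtrsim1\ \text{ for all }B\in\mathcal B,
 \qquad N\vol B\lesssim1\ \text{ for the cores}.
\end{equation}
By volume comparison, each $B^+$ meets a bounded number of members of $\mathcal B$, and their volumes are comparable to $\vol B$. We define
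\begin{align*}
 \|h\|_{m,\nu;Z}^2&=N\sum_{B\in\mathcal B}\vol B\ \sup_B\big(\rho^\nu|h|_m\big)^2,\\
 \|u\|_{m;\hM}^2&=N\sum_{B\in\mathcal B}\vol B\ \sup_B|u|_m^2,
 \qquad\qquad
 \|U\|_{m,\nu;\rP}=\sup_{\rP}\rho^\nu|U|_m .
\end{align*}

\begin{notation}
The following Banach spaces consist of $G_0$-invariant symmetric two-tensors.
\begin{itemize}
\item On $Z$: the spaces $\gE_Z$ and $\gF_Z$, with norms $\|\cdot\|_{2,1/4;Z}$ and $\|\cdot\|_{0,9/4;Z}$.
\item On $\hM$: the spaces $\gE_M$ and $\gF_M$, with norms $\|\cdot\|_{2;\hM}$ and $\|\cdot\|_{0;\hM}$.
\item On the $48N$ copies of $\rP$: the spaces $\gE_\rP$ and $\gF_\rP$ of families $(U_\gamma)$, normed by the $\ell^2$ sums of $\|U_\gamma\|_{2,1/4;\rP}$ and of $\|U_\gamma\|_{0,9/4;\rP}$. Each $U_\gamma$ is even.
\end{itemize}
\end{notation}

By \eqref{E:close} and \eqref{E:volB}, the norms on $Z$ and on the copies of $\rP$ are uniformly equivalent for tensors supported in $\{\rho\le4\rho_0\}$. The norms on $Z$ and on $\hM$ are uniformly equivalent for tensors supported in $\{\rho\ge\rho_0\}$. Finally, \eqref{E:volB} and $\rho\ge\eps$ give
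\begin{equation}\label{E:sup}
 \sup_Z|h|_2\lesssim\eps^{-1/4}\|h\|_{\gE_Z}.
\end{equation}

\subsection{The family of Einstein equations}
We look for $g=g'+h$ and use the Bianchi gauge \cite{Bi}. The equation to be solved is
\begin{equation}\label{E:gauged}
 2\big(\Ric_g+3g+\delta_g^*\beta_{g'}h\big)=0 .
\end{equation}
Its left-hand side equals $2E+Lh+Q(h)$, where
\[
 E=\Ric_{g'}+3g',\qquad L=\Delta_L^{g'}+6,
\]
and $Q$ vanishes to second order at $h=0$. Rescaling by $\rho$ shows that
\begin{equation}\label{E:Q}
 |Q(h)-Q(\tilde h)|_0\lesssim\rho^{-2}\big(|h|_2+|\tilde h|_2\big)\,|h-\tilde h|_2
\end{equation}
as long as $|h|_2$ and $|\tilde h|_2$ stay below a fixed small constant.

\begin{lemma}\label{L:error}
We have $\|E\|_{\gF_Z}\lesssim\eps^{1/2}$.
\end{lemma}

\begin{proof}
On $\{\rho\le4\eps\}$ we have $|g'-g_\eps|_3\lesssim\eps^2$, hence $|E|_0\lesssim1$. On $\{4\eps\le\rho\le\rho_0\}$ we have $g'=g_{\rm flat}+e+e'$, where $g_{\rm flat}+e$ has $\Ric=-3(g_{\rm flat}+e)$ and $g_{\rm flat}+e'=g_\eps$ is Ricci-flat. Only the term $3e'$ and the interaction of $e$ with $e'$ contribute, so
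\[
 |E|_0\lesssim|e'|_0+\rho^{-2}|e|_2\,|e'|_2\lesssim\eps/\rho .
\]
On $\{\rho_0\le\rho\le2\rho_0\}$, \eqref{E:close} gives $|E|_0\lesssim\eps$. Thus $\rho^{9/4}|E|_0\lesssim\eps$ in the cores, and these contribute $O(N\eps^2)=O(\eps)$ to $\|E\|_{\gF_Z}^2$. Elsewhere $|E|_0\lesssim N^{-3}$, which contributes $O(N\cdot N^3\cdot N^{-6})$.
\end{proof}

\section{The two limit problems}\label{S:limit}

\subsection{The filled manifold}
Let $\hL=\Delta_L^{\hg}+6$. It differs from $\nabla^*\nabla-2\Ro$ by a term of order zero and size $O(N^{-3})$.

\begin{lemma}\label{L:gap}
For large $N$, every symmetric two-tensor $u$ of class $C^2$ on $\hM$ satisfies $\int\langle\hL u,u\rangle\gtrsim\int|u|^2$.
\end{lemma}

\begin{proof}
Assume $\int|u|^2=1$ and put $q=\int\langle\hL u,u\rangle$. Let $w=r^{-3}$ on the regions $\{r\le R\}$ and $w=0$ elsewhere. By \eqref{E:Rring}, $\Ro\le1+2w+O(N^{-3})$ on all of $\hM$. Koiso's Weitzenb\"ock formula \cite{Ko}, see also \cite[12.69]{Be}, reads
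\[
 (\delta^\nabla d^\nabla+d^\nabla\delta^\nabla)u=\nabla^*\nabla u-\Ro u+u\circ\Ric ,
\]
and the operator on the left is nonnegative. So $\int|\nabla u|^2\ge3+\int\langle\Ro u,u\rangle-CN^{-3}$. It follows that
\begin{equation}\label{E:two}
 2\int(1-w)|u|^2\le q+CN^{-3},\qquad \int|\nabla u|^2\le q+C .
\end{equation}
The weight $1-w$ vanishes on $\{r=1\}$. To deal with this, consider the smooth vector field $Y=\chi(2r-2)(r-1)\partial_r$, supported in the closures of the cores. On $\{r=1\}$ it vanishes and has divergence $1$. Hence $|Y|+|1-\dv Y|\lesssim\sqrt{1-w}$ on $\hM$. Integrating by parts and using \eqref{E:two}, we find
\[
 1=\int(1-\dv Y)|u|^2-2\int\langle\nabla_Yu,u\rangle
 \lesssim(q+CN^{-3})^{1/2}(q+C)^{1/2}.
\]
For large $N$ this bounds $q$ from below by a positive constant.
\end{proof}

\begin{proposition}\label{P:outer}
For large $N$, the operator $\hL:\gE_M\to\gF_M$ is invertible and $\|\hL^{-1}\|\lesssim1$.
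\end{proposition}

\begin{proof}
The operator is elliptic, self-adjoint, positive and $G_0$-equivariant, hence invertible. Let $\hL u=F$. Lemma \ref{L:gap} gives
\[
 N\int|u|^2\lesssim N\int|F|^2\le\|F\|_{\gF_M}^2 .
\]
After unwrapping the $\theta$-circle, a filled cusp has injectivity radius bounded below. A ball of fixed radius at height $r$ in this cover projects with multiplicity $O(N/r)$, and $N/r$ is comparable to $1/\vol B$ for the nearby sets $B\in\mathcal B$. Outside the cusps the injectivity radius is bounded below. So the interior Schauder estimate gives
\[
 \sup_B|u|_2^2\lesssim\sup_{B^+}|F|_0^2+\frac1{\vol B}\int_{B^+}|u|^2 .
\]
We multiply by $N\vol B$ and sum over $\mathcal B$.
\end{proof}

\subsection{The pattern}
On $(\rP,g_1)$ one computes
\begin{equation}\label{E:barrier}
 -\Delta\rho^{-\nu}=\big(\nu(1-\nu)\rho^{-2}+\nu^2\rho^{-3}\big)\rho^{-\nu}.
\end{equation}
Multiplying by $\rho^\nu\psi^2$ and integrating by parts, we obtain the Hardy inequality
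\begin{equation}\label{E:Hardy}
 \int_\rP f\,(\partial_\rho\psi)^2\ge\int_\rP\big(\nu(1-\nu)\rho^{-2}+\nu^2\rho^{-3}\big)\psi^2
\end{equation}
for Lipschitz functions with $|\psi|+\rho|\nabla\psi|=O(\rho^{-3/4})$. Let $C^m_\nu$ denote the space of tensors on $\rP$ for which $\|\cdot\|_{m,\nu;\rP}$ is finite.

\begin{lemma}\label{L:Schw}
The operator $\Delta_L^{g_\eps}$ is an isomorphism between the even parts of $C^2_{1/4}$ and $C^0_{9/4}$. The norm of its inverse does not depend on $\eps$.
\end{lemma}

\begin{proof}
By scaling we may take $\eps=1$. Let $0<\nu<1$ and $F\in C^0_{\nu+2}$. Solve $\nabla^*\nabla U=F$ on $\{\rho\le\rho_1\}$ with zero boundary values. By Kato's inequality, $-\Delta|U|\le|F|$. So \eqref{E:barrier} and the maximum principle give
\[
 \nu(1-\nu)\,|U|\le\rho^{-\nu}\sup\rho^{\nu+2}|F| .
\]
Letting $\rho_1\to\infty$ and using Schauder estimates, we find a solution in $C^2_\nu$. By the maximum principle it is the only solution that tends to zero. Thus $\nabla^*\nabla:C^2_\nu\to C^0_{\nu+2}$ is an isomorphism.

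Since $\Ro=O(\rho^{-3})$ is a compact perturbation, $\Delta_L$ is Fredholm of index zero on the even part. If $U\in C^2_{1/4}$ lies in its kernel, then $\nabla^*\nabla U=2\Ro U\in C^0_{11/4}$, and hence $U\in C^2_{3/4}$. Proposition \ref{P:kernel} shows that $U=0$.
\end{proof}

On each copy of $\rP$ we define
\[
 L_\rP=\Delta_L^{g_\eps}+\chi\big(\rho/(4\rho_0)\big)\,\big(L-\Delta_L^{g_\eps}\big).
\]
This operator is $G_0$-equivariant, and it equals $L$ on the support of $\varphi$.

\begin{proposition}\label{P:inner}
One can fix $\rho_0$ so that, for large $N$, the operator $L_\rP:\gE_\rP\to\gF_\rP$ is invertible and $\|L_\rP^{-1}\|\lesssim1$.
\end{proposition}

\begin{proof}
By \eqref{E:close}, the norm of $L_\rP-\Delta_L^{g_\eps}:C^2_{1/4}\to C^0_{9/4}$ is at most $C(\rho_0^2+\eps/\rho_0)$, with $C$ independent of $\rho_0$. Choose $\rho_0$ small and then $N$ large, and apply Lemma \ref{L:Schw} on each copy of $\rP$. The inverse preserves $G_0$-invariance by uniqueness.
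\end{proof}

\section{The cross-cutoff system}\label{S:cross}

\subsection{The operator matrix}
Following \cite{CDDM}, we introduce the transfer operators
\[
 T_{M,\rP}\,U=L(\varphi U)-\varphi LU,\qquad
 T_{\rP,M}\,u=L(\Phi u)-\Phi\hL u .
\]
The first expression is supported in $\{2\rho_0\le\rho\le4\rho_0\}$, and we regard it as a tensor on $\hM$. The second is supported in $\{2\eps\le\rho\le2\rho_0\}$, and we regard it as a family of tensors on $\rP$. We set
\[
 \cM[\eps]=\begin{pmatrix}\hL&T_{M,\rP}\\T_{\rP,M}&L_\rP\end{pmatrix}:
 \ \gE_M\times\gE_\rP\longrightarrow\gF_M\times\gF_\rP .
\]

\begin{lemma}\label{L:ansatz}
Let $F\in\gF_Z$, and put $F_\rP=\chi(\rho/\rho_0)F$ and $F_M=F-F_\rP$. If $\cM[\eps](u,U)=(F_M,F_\rP)$, then $h=\Phi u+\varphi U$ solves $Lh=F$ on $Z$.
\end{lemma}

\begin{proof}
We have $\Phi=1$ on the supports of $F_M$ and $T_{M,\rP}U$, and $\varphi=1$ on the supports of $F_\rP$ and $T_{\rP,M}u$. Therefore
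\[
 Lh=\Phi\,(\hL u+T_{M,\rP}U)+\varphi\,(L_\rP U+T_{\rP,M}u)=\Phi F_M+\varphi F_\rP=F.\qedhere
\]
\end{proof}

\subsection{Estimates of the transfer operators}

\begin{lemma}\label{L:transfer}
We have $\|T_{M,\rP}\|\lesssim1$ and $\|T_{\rP,M}\|\lesssim\eps^{1/4}$.
\end{lemma}

\begin{proof}
The operator $T_{M,\rP}$ is of first order. Its coefficients are uniformly bounded, with their derivatives, and are supported where $\rho$ is comparable to $1$. This gives the first bound.

For the second, write $T_{\rP,M}=[L,\Phi]+\Phi(L-\hL)$. The commutator is supported in $\{2\eps\le\rho\le4\eps\}$, and $L-\hL$ is controlled by \eqref{E:close}. In a tube contained in the core $B$ we obtain
\[
 \rho^{9/4}|T_{\rP,M}u|_0\lesssim\rho^{1/4}\,\frac\eps\rho\,\sup_B|u|_2\le\eps^{1/4}\sup_B|u|_2 ,
\]
where $|u|_2$ is the unweighted local norm on $\hM$. We square, sum over the tubes and use \eqref{E:volB}.
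\end{proof}

\subsection{Inversion by a Neumann series}

\begin{theorem}\label{T:inverse}
For large $N$, the matrix $\cM[\eps]$ has a uniformly bounded inverse, and $L$ has a right inverse $\mathcal G:\gF_Z\to\gE_Z$ with $\|\mathcal G\|\lesssim1$.
\end{theorem}

\begin{proof}
Let $\cM_0$ be the diagonal part of $\cM[\eps]$. Its inverse is uniformly bounded by Propositions \ref{P:outer} and \ref{P:inner}. Write $\cM_0^{-1}\cM[\eps]=I+\mathfrak A$. The matrix $\mathfrak A$ is off-diagonal, so each nonzero entry of $\mathfrak A^2$ contains both transfer operators. By Lemma \ref{L:transfer}, $\|\mathfrak A\|\lesssim1$ and $\|\mathfrak A^2\|\lesssim\eps^{1/4}$. Hence the series
\[
 \cM[\eps]^{-1}=\sum_{j\ge0}(-\mathfrak A)^j\cM_0^{-1}
\]
converges normally, with a uniformly bounded sum. The maps $F\mapsto(F_M,F_\rP)$ and $(u,U)\mapsto\Phi u+\varphi U$ are uniformly bounded as well. By Lemma \ref{L:ansatz}, the composition of the three maps is a right inverse of $L$.
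\end{proof}

\section{Solution of the Einstein equation}\label{S:nonlin}

\begin{theorem}\label{T:Einstein}
For every sufficiently large even $N$, there is a smooth metric $g$ on $Z$ with $\Ric_g=-3g$ and $\sup_Z|g-g'|_2\lesssim\eps^{1/4}$.
\end{theorem}

\begin{proof}
a) With $h=\mathcal GF$, equation \eqref{E:gauged} becomes
\[
 F=-2E-Q(\mathcal GF).
\]
By Lemma \ref{L:error}, there is a constant $C_1$ with $\|2E\|_{\gF_Z}\le C_1\eps^{1/2}$. On the ball of radius $2C_1\eps^{1/2}$ in $\gF_Z$, estimate \eqref{E:sup} gives $\sup|\mathcal GF|_2\lesssim\eps^{1/4}$. By \eqref{E:Q}, the map $F\mapsto Q(\mathcal GF)$ has Lipschitz constant $O(\eps^{1/4})$ on this ball. For large $N$ the contraction principle yields a solution $h$ of \eqref{E:gauged} with $\sup|h|_2\lesssim\eps^{1/4}$. The equation is elliptic, so $h$ is smooth.

b) It remains to show that $\omega=\beta_{g'}h$ vanishes. We apply $\beta_g$ to \eqref{E:gauged}. The identities $\beta_g(\Ric_g+3g)=0$ and $2\beta_g\delta_g^*=\nabla^*\nabla-\Ric_g$ give $\nabla^*\nabla\omega=\Ric_g(\omega)$. Now $\Ric_g=-3g-\delta_g^*\omega$, and $|\delta_g^*\omega|\lesssim\eps^{1/4}\rho^{-2}$. Therefore
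\begin{equation}\label{E:omega}
 \int_Z\big(|\nabla\omega|^2+3|\omega|^2\big)\lesssim\eps^{1/4}\int_Z\rho^{-2}|\omega|^2 .
\end{equation}
In the tubes, $g$ is uniformly equivalent to $g_\eps$. We apply \eqref{E:Hardy}, rescaled and with $\nu=\frac12$, to the function $\varphi|\omega|$ in each tube. This gives
\[
 \int_Z\rho^{-2}|\omega|^2\lesssim\int_Z\big(|\nabla\omega|^2+|\omega|^2\big).
\]
Together with \eqref{E:omega}, this forces $\omega=0$ for large $N$.
\end{proof}

\section{Identification of the manifold}\label{S:top}

\subsection{Fundamental group and spin structure}

\begin{lemma}\label{L:pi1}
Property \eqref{E:generate} holds, and $Z$ is simply connected.
\end{lemma}

\begin{proof}
By van Kampen's theorem, $\pi_1(Z)=\Gamma/\Gamma'$, where $\Gamma'$ is the normal closure in $\Gamma$ of the curves $\lambda$ and $\sigma$ of all the cusps. This family of unoriented curves is $G$-invariant. So $\Gamma'$ is the normal closure in $W$ of the elements $s_vs_{\qi v}$ and $(s_{v'}s_{v''})^N$, $v\in\mathcal T$. Here $\alpha(v)=\pm\mathbf e_c$, and $v',v''$ are the facets at $p_v$ with labels $\pm\mathbf e_{c+1}$.

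By Lemma \ref{L:labels} (i), the relations $s_v=s_{\qi v}$ identify exactly the generators with equal labels. By Lemma \ref{L:labels} (ii), the resulting quotient of $W$ is a product of three infinite dihedral groups. The remaining relations reduce each factor to the dihedral group of order $2N$. Hence $W/\Gamma'=G$ and $\Gamma'=\Gamma$.
\end{proof}

\begin{lemma}\label{L:spin}
The manifold $Z$ is spin.
\end{lemma}

\begin{proof}
Spin structures on $M$ correspond to lifts of $\Gamma$ to ${\rm Spin}^+(4,1)$. A parabolic translation has two lifts $\pm\tau$, with $\tau$ unipotent. The lift $-\tau$ means that the corresponding circle in the flat cusp section has the bounding spin structure.

Let $n_v=(\sqrt2\,v,1)\in\R^{4,1}$ be the outward unit normals of $\Pi$, viewed in the Clifford algebra with $n_v^2=1$. They generate a central extension $\widetilde W$ of $W$ by $\{\pm1\}$. Its defining relations are $n_v^2=1$, and $n_vn_{v'}=-n_{v'}n_v$ for adjacent facets. In the Euclidean space $(\R^2)^3$, choose unit vectors $m_{\mathbf e_c}$ and $m_{-\mathbf e_c}$ in the plane of index $c$, at angle $\pi-\pi/N$. Then $n_v\mapsto m_{\alpha(v)}$ defines a homomorphism $\widetilde W\to{\rm Pin}(6)$. It sends $-1$ to $-1$ and covers $W\to G\subset O(6)$. Its kernel is therefore a lift of $\Gamma$.

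If $v',v''$ are opposite facets at a vertex, then $\langle n_{v'},n_{v''}\rangle=-1$, so $-n_{v'}n_{v''}$ is unipotent. The lift of $\lambda$ is $n_vn_{\qi v}$, because this element is sent to $m_{\alpha(v)}^2=1$. The lift of $\sigma$ is $(-1)^{N-1}(n_{v'}n_{v''})^N$, because $(m_{\alpha}m_{-\alpha})^N=(-1)^{N-1}$. Both lifts are negatives of unipotent elements. So $\lambda$ and $\sigma$ have the bounding spin structure in every cusp. The spin structure extends first over the discs that fill $\sigma$, and then over the surgeries along $\lambda$, which use the $\theta$-invariant framing.
\end{proof}

\subsection{A singular circle fibration}
Let $X$ be the Dehn filling of $M$ along the curves $\lambda$, instead of the curves $\sigma$. In this subsection we work with piecewise linear structures. In dimension four they determine the smooth structures up to diffeomorphism.

\begin{lemma}\label{L:swap}
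The manifold $Z$ is obtained from $X$ by surgery on $48N$ circles, two parallel to each curve $\sigma$.
\end{lemma}

\begin{proof}
Consider the part of $Z$ that replaces one cusp. It is a quotient of the product of an annulus and the $(\theta,\phi)$-torus. One boundary circle of the annulus corresponds to the cusp section. The other is divided into four arcs, over which the $\phi$-circle and the $\theta$-circle are collapsed in turn. Up to an isotopy of the annulus, this description is symmetric in $\theta$ and $\phi$. So the same piece arises by filling the $\theta$-circle and then performing surgery on two $\phi$-circles in the central torus.
\end{proof}

\begin{proposition}\label{P:X}
The manifold $X$ is obtained from $T^3\times S^1$ by surgery on $4N^3$ circles $\{x\}\times S^1$. In $\pi_1(X)=\pi_1(T^3)$, the curves $\sigma$ represent, up to sign, the three coordinate circles.
\end{proposition}

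\begin{proof}
a) Truncate $\Pi$ along small horospheres. This gives a four-ball $\overline\Pi$ whose boundary consists of 24 truncated octahedra and 24 cubes. Let $\Sigma_\alpha$ be the union of the cells with label $\alpha$. By Lemma \ref{L:labels}, $\Sigma_\alpha$ is a cyclic chain of four truncated octahedra and four cubes, glued along squares, and it is disjoint from $\Sigma_{-\alpha}$.

We claim that each cell of the chain is a product of a square and an interval, whose four lateral sides are its intersections with the sets $\Sigma_{\alpha'}$, $\alpha'\perp\alpha$. For the cubes this is Lemma \ref{L:labels} (iii). For the octahedra it suffices to consider the facet $v=1$. Its two ends are the squares at the vertices $(1\pm\qi)/\sqrt2$. The rest of its boundary is an annulus made of four strips, one for each $u\in\{\pm\qj,\pm\qk\}$. In the notation of \eqref{E:neighbors}, the strip consists of the hexagon shared with $v_u^+$, the square at the vertex $(1+u)/\sqrt2=p_{v_u^-}$, and the hexagon shared with $v_u^-$. It is a disc that runs from one end to the other, and it lies in $\Sigma_{\qi u}$. This proves the claim.

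Thus $\Sigma_\alpha$ is the product of a square and a circle. The nonempty double intersections of these solid tori are annuli, and the nonempty triple intersections are longitudes. We fiber the annuli by circles and extend the fibration over the solid tori. The result is a circle bundle
\[
 \partial\overline\Pi\longrightarrow\partial[0,1]^3,
\]
in which $\Sigma_{\mathbf e_c}$ and $\Sigma_{-\mathbf e_c}$ are the preimages of the faces $x_c=0$ and $x_c=1$. Its total space is $S^3$, so its Euler number is $\pm1$. We extend the projection conically to a map $\overline\Pi\to[0,1]^3$.

b) The truncation of $M$ is the quotient of $G\times\overline\Pi$ in which $(a,x)\sim(as_\alpha,x)$ whenever $x$ lies in an octahedron with label $\alpha$. Impose the same identification for all $x\in\Sigma_\alpha$. On each boundary torus this folds the circle $\lambda$ onto an interval, which turns a collar into $D^2\times T^2$. So the new quotient is $X$, and the map from a) induces a $G$-equivariant map $X\to T^3$.

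Let $\mathcal C\subset T^3$ be the set of the $8N^3$ centers of the unit cubes. Over $T^3\setminus\mathcal C$, the map is an oriented circle bundle, pulled back from the punctured cube by the folding map $T^3\to[0,1]^3$. The manifold $X$ is recovered by coning off a three-sphere at each point of $\mathcal C$. The Euler numbers on small spheres around the centers are $\pm1$, with opposite signs for adjacent cubes. The Euler numbers on the three tori $\{x_c=0\}$ vanish, because each of them folds into a face. These numbers determine the bundle.

c) We now build the same bundle differently. The scalar circle action on $S^4\subset\mathbb C^2\times\R$ has quotient $S^3$ and two fixed points of opposite signs. Group $\mathcal C$ into $4N^3$ pairs of points that are adjacent across the planes where $x_0$ is odd. Enclose the pairs in disjoint balls that avoid the tori $\{x_c=0\}$. Over each ball, take the equivariant fiber sum of $T^3\times S^1$ with $S^4$. The resulting manifold has the same Euler numbers as $X$, so it is $X$. The complement of a tubular neighborhood of a circle in $S^4$ is $D^2\times S^2$, so each fiber sum is a surgery on a fiber.

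Finally, consider the curve $\sigma$ in a cusp over a vertex with label $\pm\mathbf e_c$. It consists of $2N$ segments, each joining a facet labeled $\mathbf e_{c+1}$ to a facet labeled $-\mathbf e_{c+1}$. Its image in $T^3$ winds once in the direction $x_{c+1}$, while each of the other two coordinates stays in a unit interval.
\end{proof}

\begin{theorem}\label{T:diffeo}
For large even $N$, the manifold $Z$ is diffeomorphic to $\#_k(S^2\times S^2)$ with $k=4N^3+48N-1$.
\end{theorem}

\begin{proof}
In a four-manifold, homotopic embeddings of a disjoint union of circles are isotopic, and circles can be moved off two-spheres. By Lemma \ref{L:swap} and Proposition \ref{P:X}, $Z$ is therefore obtained from $T^4$ by surgery on $4N^3+48N$ disjoint circles, four of which are parallel to the four coordinate axes.

Perform these four surgeries first, and call the result $Z_0$. It is simply connected, with Euler characteristic $8$ and signature $0$. Each circle has two framings, so $Z_0$ belongs to a list of at most $16$ manifolds that does not depend on $N$. Each of the remaining $k-3$ surgeries takes place in a simply connected manifold, and so amounts to a connected sum with an $S^2$-bundle over $S^2$. By Lemma \ref{L:spin}, all these bundles are trivial and $Z_0$ is spin. In particular $Z_0$ has the intersection form of $\#_3(S^2\times S^2)$.

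By Wall's theorem \cite{Wa}, two closed, simply connected, smooth four-manifolds with isomorphic intersection forms become diffeomorphic after connected sum with sufficiently many copies of $S^2\times S^2$. Since our list is finite, $k-3$ copies are enough for large $N$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{T:main}
For every sufficiently large even integer $N$, the connected sum of $4N^3+48N-1$ copies of $S^2\times S^2$ carries a smooth metric $g$ with $\Ric_g=-3g$. Moreover:

(i) The same smooth manifold carries a metric of positive Ricci curvature. It has no K\"ahler metric for either orientation, and the holonomy group of $g$ is $SO(4)$.

(ii) The operator $\nabla^*\nabla-2\Ro$ of $g$ has at least $48N$ negative eigenvalues on trace-free, divergence-free tensors. In particular $g$ is linearly unstable.
\end{theorem}

\begin{proof}
The existence of $g$ follows from Theorems \ref{T:Einstein} and \ref{T:diffeo}.

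(i) Connected sums of copies of $S^2\times S^2$ have metrics of positive Ricci curvature \cite{SY}. A closed K\"ahler surface with $b_+>1$ has no metric of positive scalar curvature \cite{Wi}. A closed simply connected four-manifold with $\Ric=-3g$ is neither a Riemannian product nor a symmetric space. As $g$ is not K\"ahler, Berger's classification leaves only $SO(4)$.

(ii) We use the instability of the Schwarzschild metric, discovered in \cite{GPY}. On $(\rP,g_1)$ we have $|J|^2=4$ and $|\nabla J|^2=16f\rho^{-2}$. For $h=\rho^{-2}J$, formula \eqref{E:Rring} gives
\[
 \int_\rP|\nabla h|^2-2\langle\Ro h,h\rangle
 =64\pi^2\int_1^\infty\big(8f\rho^{-4}-4\rho^{-5}\big)\,d\rho=-\frac{64\pi^2}3 .
\]
The integral stays negative when $h$ is cut off at a large fixed radius. By Theorem \ref{T:Einstein}, in every tube $\eps^{-2}g$ converges to $g_1$ in $C^2$ on compact sets, uniformly in $\gamma$. So for large $N$ we get $48N$ test tensors with disjoint supports on which the quadratic form of $\nabla^*\nabla-2\Ro=\Delta_L+6$ is negative.

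On an Einstein manifold, the maps $\psi\mapsto\psi g$ and $\omega\mapsto\delta^*\omega$ intertwine the Hodge Laplacians with $\Delta_L$. Thus $\Delta_L+6$ preserves the orthogonal complement of the trace-free, divergence-free tensors and is positive on it. This proves (ii).
\end{proof}

\appendix

\section{The Lichnerowicz operator of the Schwarzschild metric}\label{S:kernel}

The spectrum of $\Delta_L$ on $(\rP,g_1)$ was studied in \cite{GPY}, and rigidity theorems that cover the Schwarzschild metric are proved in \cite{BGL,AA}. We give a direct proof of the statement that we use.

\begin{proposition}\label{P:kernel}
If $h\in C^2_{3/4}$ is an even symmetric two-tensor on $(\rP,g_1)$ and $\Delta_Lh=0$, then $h=0$.
\end{proposition}

\begin{proof}
Since $g_1$ is Ricci-flat, $\tr h$ and $\delta h$ are annihilated by $\nabla^*\nabla$. They tend to zero at infinity, so they vanish. Write $h=h_0+h_1+h_2$ as in \eqref{E:Rring}, with $h_0=sJ$. We use the unit vectors $e_0=f^{-1/2}\partial_\theta$ and $e_1=f^{1/2}\partial_\rho$, and a prime for the derivative along $e_1$. Put
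\[
 a=\frac1{2\rho^2\sqrt f},\qquad b=\frac{\sqrt f}\rho,\qquad w=2ab=\rho^{-3}.
\]
Then $\nabla_{e_0}e_1=ae_0$, and $\nabla_Ye_1=bY$ for $Y$ tangent to $S^2$. In steps a) to c) we show that $s$ has mean zero on every $\theta$-circle. Step d) concludes.

\smallskip
a) \emph{A closed system.} Let $\bar h$ be the average of $h$ under the rotations in $\theta$. It satisfies the same equations as $h$. Set $A=\bar h(e_0,e_0)$ and $B=\bar h(e_1,e_1)$, so that the mean of $s$ is $(A+B)/2$. Let $\zeta$ be the divergence, along the spheres, of the tangential part of $\bar h(e_1,\cdot)$. The trace of $\bar h$ along the spheres is $-A-B$. The components $00$ and $11$ of $\Delta_L\bar h=0$, and the component $1$ of $\delta\bar h=0$, read
\begin{gather}
 \Delta A+2a^2(B-A)+w(A+3B)=0,\label{E:A}\\
 \Delta B+2a^2(A-B)-2b^2(A+3B)-4b\zeta+w(3A+B)=0,\notag\\
 B'+a(B-A)+b(A+3B)+\zeta=0 .\label{E:div}
\end{gather}
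Here $\Delta A=A''+(a+2b)A'+\rho^{-2}\Delta_{S^2}A$. Eliminating $\zeta$ gives
\begin{equation}\label{E:B}
 \Delta B+4bB'+2a^2(A-B)+(2b^2+w)(A+3B)=0 .
\end{equation}

We project onto a real spherical harmonic of degree $\ell$ and keep the names $A$ and $B$. Since $h$ is even, we only need to consider even $\ell$. The system \eqref{E:A}, \eqref{E:B} has a regular singular point at $\rho=\infty$. A nonzero solution has there an expansion, differentiable term by term, with a leading term $\rho^{-\mu}(\log\rho)^j(A_0,B_0)$. The vector $(A_0,B_0)\neq0$ satisfies
\begin{equation}\label{E:indicial}
\begin{aligned}
 \big(\mu(\mu-1)-\ell(\ell+1)\big)A_0&=0,\\
 \big((\mu-2)(\mu-3)-\ell(\ell+1)\big)B_0+2A_0&=0 .
\end{aligned}
\end{equation}
So $\mu\in\{-\ell,\,2-\ell,\,\ell+1,\,\ell+3\}$, and the decay of $h$ requires $\mu>0$.

\smallskip
b) \emph{The case $\ell\ge2$.} Here $\mu\ge3$, so $A$ and $B$ are $o(\rho^{-2})$. Denote the left-hand sides of \eqref{E:A} and \eqref{E:B} by $\mathcal L_1(A,B)$ and $\mathcal L_2(A,B)$. The coefficient of $B$ in $\mathcal L_1$ and that of $A$ in $\mathcal L_2$ are positive. By \eqref{E:barrier},
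\[
 \mathcal L_i(\rho^{-2},\rho^{-2})=\big(2-\ell(\ell+1)\big)\rho^{-4}<0,\qquad i=1,2 .
\]
Suppose that $m=\sup\rho^2\max(|A|,|B|)$ is positive. The supremum is attained. After changing the sign of $(A,B)$ if necessary, one of the nonnegative functions $v_1=m\rho^{-2}-A$ and $v_2=m\rho^{-2}-B$ has a zero. Moreover $\mathcal L_i(v_1,v_2)\le-4m\rho^{-4}$.

If $v_i$ vanishes at some $\rho>1$, then $\mathcal L_i(v_1,v_2)\ge0$ at that point, which is a contradiction. Otherwise the zero is at $\rho=1$. Let $t$ be the distance to $\{\rho=1\}$. By rotational invariance, $A$ and $B$ are smooth even functions of $t$ that agree at $t=0$. Hence $v_i=c_it^2+O(t^4)$ with $c_i\ge0$ for both values of $i$. The terms with $a^2$ cancel in $\mathcal L_1+\mathcal L_2$, and this sum tends to $4(c_1+c_2)\ge0$ as $t\to0$. This is again a contradiction. So $A=B=0$.

\smallskip
c) \emph{The case $\ell=0$.} The spherical mean of $\zeta$ vanishes, so \eqref{E:div} adds to \eqref{E:indicial} the relation $(3-\mu)B_0+A_0=0$. For $\mu=1$ and for $\mu=2$, the three relations force $A_0=B_0=0$. Thus $\mu=3$. This is the largest indicial root and it is simple, so the corresponding solutions form a line. This line is spanned by
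\[
 (A,B)=(a^2,\,-a^2-w),
\]
which comes from the Hessian of the harmonic function $\frac12\log f$. That solution is unbounded at $\rho=1$. Hence $A=B=0$.

\smallskip
d) \emph{The energy identity.} The decay of $h$ allows us to integrate by parts. Split $\nabla$ into the derivatives $\nabla'$ along $\R^2$ and $\nabla''$ along $S^2$. The decomposition $h=h_0+h_1+h_2$ and the tensor $J$ are parallel for $\nabla'$. By \eqref{E:Rring},
\begin{equation}\label{E:energy}
\begin{split}
 0=4\int\big(|\nabla's|^2-4ws^2\big)&+\int\big(|\nabla'h_1|^2-w|h_1|^2\big)\\
 &+\int\big(|\nabla'h_2|^2+2w|h_2|^2+|\nabla''h|^2\big).
\end{split}
\end{equation}
The second integral is nonnegative, by Kato's inequality and \eqref{E:Hardy} with $\nu=1$.

For the first, recall that $s$ has mean zero in $\theta\in\R/4\pi\Z$. Wirtinger's inequality gives
\[
 \int|\nabla's|^2\ge\int\Big(f(\partial_\rho s)^2+\frac{s^2}{4f}\Big).
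\]
With $\psi=\sqrt f\,\rho^{-2}$ and $x=1/\rho\in(0,1)$ one computes
\[
 -\frac{\Delta\psi}\psi+\frac1{4f}-4w=\frac{1+x+x^2+x^3}4-2x^2(1-x)>0,
\]
where the sign follows from $2x^2(1-x)\le x/2$. Moreover $\int f(\partial_\rho s)^2\ge-\int s^2\,\Delta\psi/\psi$. Indeed, the boundary terms in this integration by parts vanish, because $s=O(\sqrt f)$ at $\rho=1$ and $s=O(\rho^{-3/4})$ at infinity. So the first integral in \eqref{E:energy} is positive unless $s=0$.

We conclude that $h_0=h_2=0$ and $\nabla''h=0$. For $Y$ tangent to $S^2$, this gives
\[
 0=(\nabla_Yh)(e_1,e_1)=-2b\,h(Y,e_1),\qquad
 0=(\nabla_Yh)(e_1,e_0)=-b\,h(Y,e_0).
\]
Hence $h_1=0$ as well.
\end{proof}

\end{document}
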